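\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{qn}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

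\begin{document}

\title{Commensurators of non-tempered thin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Greenberg and Shalom asked whether thin subgroups of simple Lie groups have discrete commensurators. This is known for normal subgroups of lattices. We replace normality by a spectral condition and dispense with the ambient lattice. Let $G$ be a simple Lie group with a compact Cartan subgroup and with symmetric space $X$. We show that a thin subgroup $\Gamma<G$ has discrete commensurator whenever $\lambda_0(\Gamma\backslash X)<\lambda_0(X)$. In rank one, this condition says that the critical exponent of $\Gamma$ is more than half that of a lattice. For the other simple groups we need an additional hypothesis, which holds in the case of normal subgroups of rank one arithmetic lattices. As an application, we prove the conjecture of Lyndon--Ullman and Kim--Koberda on groups generated by two rational parabolic matrices.
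\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

Throughout, $G$ is a connected, noncompact, simple real Lie group with trivial center, and $X$ is its symmetric space. An element $g\in G$ \emph{commensurates} a subgroup $\Gamma$ if $\Gamma\cap g^{-1}\Gamma g$ has finite index in both $\Gamma$ and $g^{-1}\Gamma g$. Such elements form a group $\Comm_G(\Gamma)$. When $\Gamma$ is Zariski dense, this group is either discrete or dense. For lattices, the dichotomy detects arithmeticity.

\begin{theorem}[Margulis \cite{Mar}]\label{thm:margulis}
A lattice in $G$ is arithmetic if and only if its commensurator is dense.
\end{theorem}

A discrete Zariski dense subgroup of infinite covolume is called \emph{thin}. The following question goes back to Greenberg \cite{Gre} and Shalom (see \cite{LLR}).

\begin{qn}\label{q:main}
Does every thin subgroup of $G$ have discrete commensurator?
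\end{qn}

The answer is yes for finitely generated Fuchsian and Kleinian groups, and for groups whose limit set is a proper subset of the boundary \cite{Gre,LLR,Mj}. Koberda and Mj \cite{KM1,KM2} gave a positive answer for a normal subgroup $\Gamma$ of a rank one arithmetic lattice $\Lambda$, provided that $\Lambda/\Gamma$ surjects onto $\bZ$. Fisher, Mj and van Limbeek \cite{FMvL} then treated all normal subgroups of lattices. Both arguments rely on the presence of a lattice that normalizes $\Gamma$.

\subsection{Main result}
Write $\lambda_0$ for the bottom of the $L^2$--spectrum of the Laplacian. One always has $\lambda_0(\Gamma\backslash X)\le\lambda_0(X)$, and we call $\Gamma$ \emph{non-tempered} if the inequality is strict. In rank one, this is equivalent to $\delta(\Gamma)>h/2$, where $\delta(\Gamma)$ is the critical exponent and $h$ is the volume entropy of $X$ (see \cite{Cor}).

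\begin{theorem}\label{thm:main}
Let $\Gamma<G$ be discrete, Zariski dense and non-tempered. Suppose that one of the following holds.
\begin{enumerate}
\item $G$ has a compact Cartan subgroup, and $\Comm_G(\Gamma)$ is not discrete.
\item There are commuting elements $t\in\Comm_G(\Gamma)$ and $\gamma_0\in\Gamma$, possibly with $\gamma_0=1$, such that $\langle t,\gamma_0\rangle$ is not discrete.
\end{enumerate}
Then $\Gamma$ is an arithmetic lattice.
\end{theorem}

We do not assume that $\Gamma$ is finitely generated, that it lies in a lattice, or that it has algebraic entries. The only rank one groups without a compact Cartan subgroup are those locally isomorphic to $\mathrm{SO}(2m+1,1)$.

\begin{cor}\label{cor:rankone}
Let $G$ have rank one, and let $\Gamma<G$ be thin with $\delta(\Gamma)>h/2$. Then $\Comm_G(\Gamma)$ is discrete in each of the following cases:
\begin{enumerate}
\item $G$ is not locally isomorphic to $\mathrm{SO}(2m+1,1)$ for any $m\geq1$;
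\item $\Gamma$ is contained in an arithmetic lattice which commensurates it.
\end{enumerate}
\end{cor}

The inequality $\delta(\Gamma)>h/2$ holds for infinite normal subgroups of lattices \cite{GL1}, so part (2) contains the main theorem of \cite{KM2}, with no condition on the quotient. The inequality also holds for confined subgroups \cite{GL2}, for typical subgroups of a non-atomic invariant random subgroup \cite{GL1}, and for nonelementary Fuchsian groups containing a parabolic \cite{Bea}. It passes to larger discrete groups. Thus part (1) applies, for instance, to every thin group that \emph{contains} an infinite normal subgroup of a lattice.

The case of Fuchsian groups settles a problem of Lyndon and Ullman \cite{LU}, stated as a conjecture by Kim and Koberda \cite{KK}.

\begin{cor}\label{cor:LU}
Let $q\in(-4,4)$ be a rational number with denominator $s>1$. Then
\[
\Delta_q=\left\langle\begin{pmatrix}1&0\\1&1\end{pmatrix},\begin{pmatrix}1&q\\0&1\end{pmatrix}\right\rangle
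\]
has finite index in $\SL_2(\bZ[1/s])$. In particular, $\Delta_q$ is not free.
\end{cor}

Theorem~\ref{thm:main} does not answer Question~\ref{q:main} in full. It says nothing about tempered groups. Moreover, when $G$ has no compact Cartan subgroup, we do not know how to replace hypothesis (2) by mere non-discreteness of the commensurator.

\subsection{Tools and techniques}
The proof studies the Hecke operator of $t$ on $\Gamma\backslash G$.

\smallskip\noindent{\bf Unique factorization:}
Willis's theory of tidy subgroups lets us arrange that the double cosets $\Gamma t^n\Gamma$ multiply without cancellation. Their union is a dense semigroup, and the number of its elements in a fixed ball has a positive exponential growth rate $\theta$.

\smallskip\noindent{\bf Equidistribution and volume:}
The product theorem for simple Lie groups shows that these elements reach every small ball with the expected frequency, up to subexponential error. If $\Gamma$ is non-tempered and $\Gamma\backslash G$ is too large, then paths that leave a compact set and return produce more elements than $\theta$ allows. In higher rank this already makes $\Gamma$ a lattice. In rank one it forces subexponential volume growth.

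\smallskip\noindent{\bf Shearing:}
In the case of subexponential growth, the geodesic flow shears nearby Hecke points apart along horocycles. This makes the powers of the Hecke operator decay exponentially on derivatives, which is impossible in infinite volume.

\smallskip\noindent{\bf Relationship with existing literature:}
Totally disconnected completions were used for related problems by Shalom and Willis \cite{SW} and in \cite{FMvL}. Brody, Fisher, Mj and van Limbeek \cite{BFMvL} observed that Corollary~\ref{cor:LU} would follow from a positive answer to Question~\ref{q:main}. Corollary~\ref{cor:rankone}(2) bears on the Margulis--Zimmer conjecture, for whose non-uniform case see \cite{SVW}.

Section~\ref{sec:equi} adapts the method of Bourgain and Gamburd \cite{BG}, as developed in \cite{BdS,BISG}. The difference is that we may lose only subexponential factors, and that the entries need not be algebraic. The comparison of volume with $\lambda_0$ in Section~\ref{sec:vol} is in the spirit of Brooks \cite{Bro}. Section~\ref{sec:subexp} borrows the contraction argument of Eskin and Margulis \cite{EM}, the shearing of Hecke neighbors from Ratner's work as used by Lindenstrauss \cite{Lin}, and the van der Corput method of Venkatesh \cite{Ven}. Spectral gaps for commuting actions replace property (T) in a similar way in \cite{BGL}; see also \cite{MY}.

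\subsection{Structure of the paper}
Section~\ref{sec:gen} constructs the semigroup, and Section~\ref{sec:equi} proves its equidistribution. Section~\ref{sec:vol} derives the volume estimate, and Section~\ref{sec:subexp} treats subexponential growth. The results above are proved in Section~\ref{sec:proof}.

\bigskip\noindent{\bf Remarks on notation:}
We write $\fg$ for the Lie algebra of $G$, $d=\dim G$, $K$ for a maximal compact subgroup, and $m$ for Haar measure. The Killing form and Cartan involution give a left-invariant, right $K$--invariant metric on $G$. We write $|g|$ for the distance from $g$ to the identity, $B(\rho)$ for the ball of radius $\rho$ about the identity, and $B=B(1)$. Thus $\|\Ad g\|\le e^{C|g|}$. We put $Y=\Gamma\backslash G$, let $Y_R$ be the image of $B(R)$ in $Y$, and set $\pi(g)f(y)=f(yg)$. The letters $c,C$ in estimates denote positive constants that may change from line to line.

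\section{Generalities on discrete subgroups and Hecke operators}\label{sec:gen}

Until Section~\ref{sec:proof}, we assume that $\Gamma$ is discrete and Zariski dense, and that $t,\gamma_0$ are as in Theorem~\ref{thm:main}(2).

\begin{lemma}\label{lem:walk}
There is a finitely supported symmetric probability measure $\mu$ on $\Gamma$ such that
\[\mu^{*N}\{\gamma:\gamma z\gamma^{-1}=z'\}\le e^{-cN}\]
for all $N\geq 1$ and all $z,z'\in G\setminus\{1\}$.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the compact space of nonzero proper subspaces of $\fg$. The group $G$ has no fixed point in $\mathcal V$. By Furstenberg's lemma \cite[\S3.2]{Zim}, the unbounded Zariski dense group $\Gamma$ preserves no probability measure on $\mathcal V$. So the permutation representation of $\Gamma$ on $\ell^2(\mathcal V)$ has no almost invariant vectors, and some $\mu$ acts on it with norm less than one. The lemma follows, because $z\mapsto\ker(\Ad z-1)$ is an equivariant map from $G\setminus\{1\}$ to $\mathcal V$.
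\end{proof}

\begin{prop}\label{prop:tidy}
After replacing $\Gamma$ by a commensurable group, the sets $\Sigma_n=\Gamma t^n\Gamma$, for $n\geq0$, have the following properties.
\begin{enumerate}
\item There is an integer $D$ such that $|\Gamma\backslash\Sigma_n|=D^n$, and $\Sigma_n\Sigma_{n'}=\Sigma_{n+n'}$.
\item The factorization $c=c_1c_2$ of an element of $\Sigma_{n+n'}$, with $c_1\in\Sigma_n$ and $c_2\in\Sigma_{n'}$, is unique up to replacing $(c_1,c_2)$ by $(c_1\gamma,\gamma^{-1}c_2)$ with $\gamma\in\Gamma$.
\item The semigroup $\Sigma=\bigcup_n\Sigma_n$ is dense in $G$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Delta=\langle\Gamma,t\rangle$. The closure of $\Delta$ in the permutation group of $\Delta/\Gamma$ is totally disconnected and locally compact, and the closure of $\Gamma$ is compact and open. By Willis \cite{Wil} (see also \cite{Mol}), this group has a compact open subgroup $\mathcal U$ such that
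\[[\mathcal U:\mathcal U\cap t^{-n}\mathcal Ut^n]=[\mathcal U:\mathcal U\cap t^{-1}\mathcal Ut]^n\qquad(n\geq0).\]
Replace $\Gamma$ by the preimage of $\mathcal U$ in $\Delta$. Then $|\Gamma\backslash\Sigma_n|=D^n$ for some $D$.

Write $\Sigma_n=\bigsqcup\Gamma a_i$ and $\Sigma_{n'}=\bigsqcup\Gamma b_j$. The set $\Sigma_n\Sigma_{n'}=\bigcup\Gamma a_ib_j$ contains $\Sigma_{n+n'}$, which has $D^{n+n'}$ cosets. Hence the two sets coincide, and the cosets $\Gamma a_ib_j$ are distinct. This gives (1) and (2).

Replace $\gamma_0$ by a power lying in the new group $\Gamma$. There are nontrivial elements $t^{n_i}\gamma_0^{m_i}\to1$. Since $\Gamma$ is discrete, we may assume after inverting that $n_i\geq1$. Then $t^{n_i-1}\gamma_0^{m_i}\to t^{-1}$. So the closure of $\Sigma$ is a non-discrete, Zariski dense subgroup, and is therefore $G$.
\end{proof}

Finite covolume and $\lambda_0$ are invariants of commensurability, so we make this replacement once and for all. For compact $E\subset G$ we record two consequences. By (2),
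\begin{equation}\label{eq:fact}
(\Sigma_n\cap E)\times\Sigma_{n'}\longrightarrow\Sigma_{n+n'}\quad\text{is at most $C_E$--to--one,}
\end{equation}
where $C_E=|\Gamma\cap E^{-1}E|$. By (3),
\begin{equation}\label{eq:steer}
E\subset SB\cap S^{-1}B\quad\text{for some finite set }S\subset\Sigma.
\end{equation}

\begin{lemma}\label{lem:sep}
There is a $C_0$ such that for $n\geq1$, distinct elements of $\Sigma_n$ are at distance at least $e^{-C_0n}$.
\end{lemma}

\begin{proof}
Let $z\ne1$ lie in $\Sigma_n^{-1}\Sigma_n$. The group $\Gamma_z=\Gamma\cap z^{-1}\Gamma z$ has index at most $e^{Cn}$ in $\Gamma$. By Cauchy--Schwarz, $\mu^{*2N}(\Gamma_z)\geq e^{-Cn}$ for every $N$. Lemma~\ref{lem:walk}, with $N$ a large multiple of $n$, gives an element $\gamma\in\Gamma_z$ with $|\gamma|\le Cn$ that does not commute with $z$. Then $z\gamma z^{-1}\gamma^{-1}$ is a nontrivial element of $\Gamma$, of size at most $e^{Cn}|z|$. Since $\Gamma$ is discrete, $|z|\geq e^{-C_0n}$.
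\end{proof}

\begin{lemma}\label{lem:growth}
Let $Z_n=|\Sigma_n\cap B|$. There is a $\theta\in(0,\infty)$ such that $\max_{n\le N}Z_n=e^{\theta N+o(N)}$. Moreover, $D>1$.
\end{lemma}

\begin{proof}
Put $Z_N^*=\max_{n\le N}Z_n$. By \eqref{eq:fact} and \eqref{eq:steer}, we have $Z_N^*Z_{N'}^*\le CZ^*_{N+N'+C}$. Fekete's lemma shows that $\theta$ exists, and that it is positive if $Z_n$ is unbounded. By Lemma~\ref{lem:walk}, for each $k$ there is a finite subset of $\Gamma$ under which every $z\neq1$ has at least $k$ distinct conjugates. Take $z\in\Sigma\setminus\{1\}$ very close to the identity, say $z\in\Sigma_n$. These conjugates then lie in $\Sigma_n\cap B$, so $Z_n\geq k$. Finally, $Z_n\le CD^n$, so $0<\theta\le\log D$.
\end{proof}

We define the Hecke operators on functions on $Y$ by
\[T_nf(\Gamma x)=\sum_{c\in\Gamma\backslash\Sigma_n}f(\Gamma cx).\]
They commute with $\pi(G)$, and $T_n=T_1^n$ by Proposition~\ref{prop:tidy}. The adjoint $T_n^*$ is given by the same formula with $\Sigma_n^{-1}$ in place of $\Sigma_n$. Both $T_n$ and $T_n^*$ send functions supported in $Y_R$ to functions supported in $Y_{R+Cn}$.

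\section{Equidistribution of Hecke points}\label{sec:equi}

In this section and the next, $P\lesssim Q$ means $P\le e^{o(R)}Q$ as $R\to\infty$, and $P\approx Q$ means $P\lesssim Q\lesssim P$. Fix a non-increasing function $s\colon[0,\infty)\to(\theta,\infty)$ which tends to $\theta$ so slowly that
\begin{equation}\label{eq:upper}
\sum_n(n+1)e^{-s(R)n}Z_n\lesssim1.
\end{equation}
For $E\subset G$, put $W_R(E)=\sum_ne^{-s(R)n}|\Sigma_n\cap E|$. Our goal is the following lower bound.

\begin{prop}\label{prop:equi}
Uniformly for $x$ in any compact set, $W_R(xB(e^{-R/2}))\gtrsim e^{-dR/2}$.
\end{prop}

\subsection{Efficient measures}
We use two results on product sets. Let $N(A,\rho)$ be the number of balls of radius $\rho$ needed to cover $A$. A symmetric set $\cA$ is an \emph{$L$--approximate group} if $\cA^2$ is covered by $L$ left translates of $\cA$.

\begin{theorem}[de Saxc\'e \cite{dS}; in this form, \cite{HdS}]\label{thm:product}
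There is a neighborhood $\mathcal O$ of the identity in $G$ with the following property. For every $\kappa>0$ there is an $\varepsilon>0$ such that for all small $\rho_0$, if $A\subset\mathcal O$ satisfies
\begin{enumerate}
\item $N(A,\rho_0)\le\rho_0^{-d+\kappa}$,
\item $N(A,\rho)\geq\rho_0^{\varepsilon}\rho^{-\kappa}$ for all $\rho\geq\rho_0$,
\item $A$ is not contained in the $\rho_0^\varepsilon$--neighborhood of any proper closed connected subgroup,
\end{enumerate}
then $N(AAA,\rho_0)\geq\rho_0^{-\varepsilon}N(A,\rho_0)$.
\end{theorem}

\begin{theorem}[Tao {\cite[Theorem 6.10]{Tao}}]\label{thm:bsg}
Let $A$ lie in a fixed compact subset of $G$, let $0<\rho<1$, and let $L\geq2$. Suppose that the set of quadruples $(a_1,\ldots,a_4)$ of elements of $A$ for which $a_1a_2$ is within $\rho$ of $a_3a_4$ has $\rho$--covering number at least $N(A,\rho)^3/L$. Then there are an $L^C$--approximate group $\cA$ and elements $x,y$, all in another fixed compact set, such that
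\[N(\cA,\rho)\le L^CN(A,\rho),\qquad N(A\cap x\cA,\rho),\ N(A\cap\cA y,\rho)\geq L^{-C}N(A,\rho).\]
\end{theorem}

\begin{defn}
A family of probability measures $\nu=\nu_R$, indexed by an unbounded set of $R$, is \emph{efficient} if the measures are supported in a common compact set, each $\nu_R$ is supported on a single $\Sigma_n$ with $n=n_R$, and $\max_c\nu_R(c)\lesssim e^{-s(R)n}$.
\end{defn}

Efficiency is preserved by convolution, by \eqref{eq:fact}. It is also preserved by translating by a fixed element of $\Sigma$, and by conditioning on sets of mass $\gtrsim1$. We write
\[\|\nu\|_R=\sup_x\nu(xB(e^{-R})).\]
Convolving on either side with a probability measure supported in a fixed compact set increases the largest mass of a ball of given radius by at most a bounded factor.

\begin{lemma}\label{lem:flat}
There is an efficient family, defined for all large $R$, with $\|\nu\|_R\lesssim e^{-dR}$.
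\end{lemma}

\begin{proof}
It suffices to find such a family, supported in $B$, along a subsequence of any given sequence $R\to\infty$. Let $\alpha\le d$ be the supremum of $\lim-R^{-1}\log\|\nu\|_R$, over all efficient families on subsequences along which this limit exists. By conditioning on a small ball and translating, we may restrict to families supported in $B$. A diagonal argument then shows that the supremum is attained by some family $\nu$. We work along its subsequence. Every efficient family $\nu'$ satisfies
\begin{equation}\label{eq:extremal}
\|\nu'\|_R\gtrsim e^{-\alpha R}.
\end{equation}
Suppose that $\alpha<d$. Choose $0<\kappa<\min\{1,\,d-\alpha,\,\theta/(2C_0)\}$, and let $\varepsilon$ be given by Theorem~\ref{thm:product}. Put $\rho_0=e^{-R}$.

\smallskip\noindent\emph{Step 1: non-concentration.}
For $0<a\le1$, choose $n\le aR/C_0$ maximizing $Z_n$, and let $\eta_a$ be the uniform measure on $\Sigma_n\cap B$. This family is efficient by Lemma~\ref{lem:growth}. By Lemma~\ref{lem:sep}, it gives mass $\lesssim e^{-\theta aR/C_0}$ to every ball of radius $e^{-aR}$. Convolve $\nu$ with $\eta_{2^{-j}}$ for $1\le j\le J$, where $2^{-J}\le\varepsilon/10$. We still have $\|\nu\|_R\approx e^{-\alpha R}$, and now also
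\begin{equation}\label{eq:frostman}
\nu(xB(\rho))\lesssim\rho^\kappa\qquad\text{for all $x$ and all }\rho_0\le\rho\le\rho_0^{\varepsilon/10}.
\end{equation}
Both properties survive conditioning on sets of mass $\gtrsim1$.

\smallskip\noindent\emph{Step 2: an approximate group.}
Partition $G$ into cells of diameter at most $\rho_0$, each containing a ball of radius $\rho_0/10$. Any efficient family gives mass $\gtrsim1$ to a union of cells whose masses agree up to a factor of two. Conditioning on this union and using \eqref{eq:extremal}, we see that these masses are $\gtrsim e^{-\alpha R}$. Thus we may assume that $\nu$ is supported on a union $A$ of $\approx e^{\alpha R}$ cells, each of mass $\approx e^{-\alpha R}$. The same observation, applied to $\nu*\nu$, gives
\[\sum_{\text{cells }Q}(\nu*\nu)(Q)^2\gtrsim e^{-\alpha R}.\]
So there are $\gtrsim e^{3\alpha R}$ quadruples of cells of $A$ for which $Q_1Q_2$ comes within $\rho_0$ of $Q_3Q_4$. Theorem~\ref{thm:bsg}, at a scale comparable to $\rho_0$, applies with $L=e^{o(R)}$ and produces $\cA,x,y$.

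Let $A'$ and $A''$ be the unions of the cells of $A$ that meet $x\cA$ and $\cA y$ respectively. Both have mass $\gtrsim1$. Replace $\cA$ by $B(C\rho_0)\cA B(C\rho_0)$ for a large constant $C$. Then $\cA$ is still an $e^{o(R)}$--approximate group, $x\cA$ and $\cA y$ contain neighborhoods of $A'$ and $A''$ whose radii are large multiples of $\rho_0$, and
\[m(\cA)\approx v:=e^{(\alpha-d)R}.\]

\smallskip\noindent\emph{Step 3: conjugates of $\cA$.}
Choose $\gamma_1=1,\gamma_2,\ldots,\gamma_k\in\Gamma$ such that the operators $\Ad\gamma_i$ have the same linear span as $\Ad(G)$. Let $\gamma=\gamma_j^{-1}\gamma_i$, and let $\nu',\nu''$ be $\nu$ conditioned on $A',A''$. The family $\nu'*\delta_\gamma*\nu''$ is efficient, so it gives mass $\gtrsim e^{-\alpha R}$ to some ball $gB(\rho_0)$. Hence $Q'\gamma Q''$ meets this ball for $\gtrsim e^{\alpha R}$ pairs of cells $Q'\subset A'$, $Q''\subset A''$. Each $Q'$ occurs in boundedly many pairs. It follows that
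\[E=x\cA\cap gy^{-1}\cA\gamma^{-1}\]
has measure $\gtrsim v$. Since $E^{-1}E\subset\cA^2\cap\gamma\cA^2\gamma^{-1}$, the sets $\cA_i=\gamma_i\cA\gamma_i^{-1}$ satisfy $m(\cA_i^2\cap\cA_j^2)\gtrsim v$.

A maximal disjoint family of translates $a(\cA_i^2\cap\cA_j^2)$, with $a\in\cA_i$, lies in $\cA_i^3$ and so has $\lesssim1$ members. Therefore $\cA_i$ is covered by $\lesssim1$ left translates of $\cA_j^4$, and hence of $\cA_j$. Consequently, any product of six of the sets $\cA_i$ has $\rho_0$--covering number $\lesssim e^{\alpha R}$.

\smallskip\noindent\emph{Step 4: the contradiction.}
Let $A_1$ be the intersection of $A''$ with a ball of small fixed radius, chosen so that $\nu(A_1)\gtrsim1$. Put
\[A_0=\bigcup_i\gamma_iA_1A_1^{-1}\gamma_i^{-1}\subset\mathcal O.\]
As $A_1A_1^{-1}\subset\cA^2$, Step 3 gives
\[e^{\alpha R}\lesssim N(A_0,\rho_0)\le N(A_0^3,\rho_0)\lesssim e^{\alpha R}.\]
So $A_0$ satisfies hypothesis (1) of Theorem~\ref{thm:product} and violates its conclusion. Hypothesis (2) follows from \eqref{eq:frostman}.

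By \eqref{eq:frostman} again, $A_1A_1^{-1}$ contains an element $\exp Z$ with $Z$ small and $|Z|\geq c\rho_0^{\varepsilon/10}$. The vectors $\Ad(\gamma_i)Z$ span $\fg$, and $\fg$ is simple. By compactness, for every nonzero proper subspace $\mathfrak q\subset\fg$, some $\ad(\Ad(\gamma_i)Z)$ sends a unit vector of $\mathfrak q$ to distance at least $c|Z|$ from $\mathfrak q$. Hence $\gamma_i(\exp Z)\gamma_i^{-1}$ is at distance at least $c|Z|$ from every subgroup with Lie algebra $\mathfrak q$. The same is clear for the trivial subgroup. This is hypothesis (3), and we have contradicted Theorem~\ref{thm:product}.
\end{proof}

\subsection{From flatness to a lower bound}
The next lemma is a variant of the mixing inequality of \cite{BISG}.

\begin{lemma}\label{lem:mixing}
Let $\sigma$ be a unitary representation of $G$, and let $f\in L^2(G)$ be supported in a compact set $E$. Then for all $z\in G$,
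\[\|(\sigma(z)-1)\sigma(f)\|\le C(E)\,|z|^{1/3}\|f\|_2.\]
\end{lemma}

\begin{proof}
Taking adjoints, it suffices to bound $\sigma(f)(\sigma(z)-1)$ for small $z$. The algebra $\fg$ has a basis of vectors $U$, for each of which $[H,U]=U$ for some $H\in\fg$. By telescoping, we may assume that $z=\exp(\tau U)$ for one of these vectors.

On the spectral subspace of $-iU$ corresponding to $[-N,N]$, the operator $\sigma(z)-1$ has norm at most $N|\tau|$. Let $v$ lie in the orthogonal complement. Apart from its $U$--invariant vectors, a representation of the group $\{\exp(xU)\exp(yH)\}$ is realized on vector-valued $L^2$ functions of $\xi\in\bR$. Here $\exp(xU)$ multiplies by $e^{ix\xi}$, and $\exp(yH)$ dilates. Plancherel's formula in $x$ gives, for every $w$,
\[\int_{|y|\le1}\int_\bR|\langle\sigma(\exp(xU)\exp(yH))v,w\rangle|^2\,dx\,dy\le C\|w\|^2\int\|v(\xi)\|^2\frac{d\xi}{|\xi|}\le\frac CN\|v\|^2\|w\|^2.\]
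Averaging over left translates, we obtain $\int_E|\langle\sigma(g)v,w\rangle|^2dg\le CN^{-1}\|v\|^2\|w\|^2$. Thus $\|\sigma(f)v\|\le CN^{-1/2}\|f\|_2\|v\|$. Altogether,
\[\|\sigma(f)(\sigma(z)-1)\|\le C(N|\tau|+N^{-1/2})\|f\|_2,\]
and we take $N=|\tau|^{-2/3}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:equi}]
Take $\nu$ as in Lemma~\ref{lem:flat}, and let $f$ be its convolution with the uniform probability density on $B(e^{-R})$. Then $\|f\|_2\lesssim1$. Lemma~\ref{lem:mixing}, for the left regular representation, shows that $f*f*f$ is H\"older continuous with exponent $1/3$ and constant $\lesssim1$. It is a probability density on a fixed compact set, so it is at least $c$ on a ball $x_RB(2r_R)$, where $x_R$ is bounded and $r_R=e^{-o(R)}$. Thus $\nu^{*3}(xB(e^{-R/2}))\geq ce^{-dR/2}$ for $x\in x_RB(r_R)$. Since $\nu^{*3}$ is efficient, there is an $n=n(R)$ such that
\begin{equation}\label{eq:local}
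e^{-s(R)n}\,|\Sigma_n\cap xB(e^{-R/2})|\gtrsim e^{-dR/2}\qquad\text{for all }x\in x_RB(r_R).
\end{equation}

It remains to remove the restriction on $x$. Put
\[L(R)=\sup_{x\in B}\big(-\log W_R(xB(e^{-R/2}))\big)-dR/2.\]
This function is bounded above on bounded intervals, since $\Sigma$ is dense. By \eqref{eq:steer}, replacing $B$ by a larger compact set changes it by $O(1)$.

Fix $0<\eta<1/2$, and let $x\in B$. If $c_1\in xx_R^{-1}B(e^{-\eta R/2})$ and $R$ is large, then $c_1^{-1}x\in x_RB(r_R)$. So \eqref{eq:local} counts the elements $c_2\in\Sigma_n$ with $c_1c_2\in xB(e^{-R/2})$. Sum over all such $c_1\in\Sigma$, using \eqref{eq:fact} and $W_R\geq W_{\eta R}$. We obtain $L(R)\le L(\eta R)+d\eta R$ for all large $R$. By iteration, $L(R)\le2d\eta R+O_\eta(1)$. As $\eta$ is arbitrary, the proposition follows.
\end{proof}

\section{Volume growth and the bottom of the spectrum}\label{sec:vol}

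For a compact $K$--invariant set $F\subset Y$ with nonempty interior, put $\phi_F(g)=\vol(F\cap Fg)$. This is a bi-$K$--invariant matrix coefficient of $\pi$, and $\phi_F(g^{-1})=\phi_F(g)$.

\begin{prop}\label{prop:vol}
As $g\to\infty$ in $G$, we have $\vol(FgK)\,\phi_F(g)^2\le e^{o(|g|)}$.
\end{prop}

\begin{proof}
Let $R$ be a large constant multiple of $|g|$. Put $\cT=\sum_ne^{-s(R)n}T_n$ and $F'=F\overline B$. Let $\tilde F\subset G$ be a compact set projecting onto $F$. A point of $FgK$ has the form $y=\Gamma xgk$, with $x\in\tilde F$ and $k\in K$. The set
\[E=\{c\in\tilde Fx^{-1}:\Gamma cxgk\in F\}\]
has measure at least $\phi_F(g)$. Integrating Proposition~\ref{prop:equi} over $E$ gives $W_R(EB(e^{-R/2}))\gtrsim\phi_F(g)$.

By the choice of $R$, we have $\Gamma cxgk\in F'$ for all $c\in EB(e^{-R/2})$. Each coset $\Gamma c$ meets this bounded set in boundedly many points. Therefore $\cT1_{F'}(y)\gtrsim\phi_F(g)$. Applying Proposition~\ref{prop:equi} to $E^{-1}$ instead, we get $\cT^*1_{F'}(y)\gtrsim\phi_F(g)$. Hence
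\[\vol(FgK)\,\phi_F(g)^2\lesssim\langle\cT1_{F'},\cT^*1_{F'}\rangle=\sum_n(n+1)e^{-s(R)n}\langle T_n1_{F'},1_{F'}\rangle.\]
Finally, $\langle T_n1_{F'},1_{F'}\rangle\le C|\Sigma_n\cap E'|$ for a fixed compact set $E'$. So the right side is $\lesssim1$, by \eqref{eq:steer} and \eqref{eq:upper}.
\end{proof}

The next result is the only place where non-temperedness is used.

\begin{prop}\label{prop:subexp}
Suppose that $\Gamma$ is non-tempered. If $G$ has real rank at least two, then $\Gamma$ is a lattice. If $G$ has rank one, then $\vol(Y_R)=e^{o(R)}$.
\end{prop}

\begin{proof}
Write $\lambda=\lambda_0(\Gamma\backslash X)$, and let $\mathcal L\geq0$ be the Laplacian. View the heat kernel $p_\tau$ of $X$ as a bi-$K$--invariant probability density on $G$. Every bounded compactly supported function on $\Gamma\backslash X$ is dominated by a multiple of $e^{-\mathcal L}1_F$. So $\lambda$ lies in the support of the spectral measure of $1_F$, and
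\[\int_Gp_\tau\phi_F=\langle e^{-\tau\mathcal L}1_F,1_F\rangle=e^{-\lambda\tau+o(\tau)}.\]
Since $p_\tau\le Ce^{-\lambda_0(X)\tau}$ for $\tau\geq1$ and $\lambda<\lambda_0(X)$, the region $|g|\le c\tau$ contributes negligibly for small $c$. So does the region $|g|\geq C\tau$ for large $C$, by the Gaussian upper bound.

Let $\Omega$ be a compact neighborhood of the identity in the split torus of a Cartan decomposition of $G$, and put $F'=F\Omega K$. The remaining region is covered by polynomially many sets $Ka\Omega K$ with $a$ in this torus, and $\phi_F\le\phi_{F'}(a)$ on such a set. Thus there is an $a=a(\tau)$, with $c\tau\le|a|\le C\tau$, such that
\begin{equation}\label{eq:shell}
w\,\phi_{F'}(a)\geq e^{-\lambda\tau-o(\tau)},\qquad\text{where }w=\int_{Ka\Omega K}p_\tau.
\end{equation}
The function $e^{-\tau\mathcal L}1_F$ has integral at least $w\vol(F)$ over $F'aK$.

Let $1<p<2$, with conjugate exponent $p'$. For a nonnegative solution $u$ of the heat equation,
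\[\frac{d}{d\tau}\int u^p=-\frac4{p'}\int|\nabla u^{p/2}|^2\le-\frac{4\lambda}{p'}\int u^p.\]
So $\|e^{-\tau\mathcal L}1_F\|_p\le Ce^{-4\lambda\tau/(pp')}$. Write $2/p'=1-x$, so that $4/(pp')=1-x^2$. H\"older's inequality and Proposition~\ref{prop:vol} give
\[w\le Ce^{-(1-x^2)\lambda\tau}\vol(F'aK)^{1/p'}\le e^{-(1-x^2)\lambda\tau+o(\tau)}\phi_{F'}(a)^{x-1}.\]
Comparing with \eqref{eq:shell}, we find that $\phi_{F'}(a)\geq e^{-x\lambda\tau-o(\tau)}$. Since $x\in(0,1)$ is arbitrary, the matrix coefficient $\phi_{F'}$ does not decay exponentially.

In higher rank, the $K$--invariant matrix coefficients of a unitary representation without invariant vectors decay exponentially \cite{Cow}. So $L^2(Y)$ has a nonzero invariant vector, and $\Gamma$ is a lattice.

In rank one, $\phi_{F'}$ is an integral of spherical functions $\varphi_{\lambda'}$ against the spectral measure of $1_{F'}$. For $\lambda'\geq\lambda$ we have $|\varphi_{\lambda'}|\le\varphi_\lambda$, which decays exponentially unless $\lambda=0$. Hence $\lambda=0$. Now $\varphi_{\lambda'}$ is positive for $\lambda'\le\lambda_0(X)$, and its rate of decay tends to $0$ with $\lambda'$. The rest of the spectrum decays at a fixed exponential rate. Therefore $\phi_F(g)\geq e^{-o(|g|)}$ as $g\to\infty$, for every $F$. Proposition~\ref{prop:vol} gives $\vol(FgK)\le e^{o(|g|)}$. For suitable $F$, the set $Y_R$ is covered by $O(R)$ such sets with $|g|\le CR$.
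\end{proof}

\section{Quotients of subexponential growth}\label{sec:subexp}

In this section, $G$ has rank one and $\vol(Y_R)=e^{o(R)}$. The symbol $\lesssim$ now hides factors $e^{o(n)}$. We will prove the following.

\begin{prop}\label{prop:finite}
Under these assumptions, $Y$ has finite volume.
\end{prop}

Write $T_1^*1=D'$. For a compact set $F$ of positive volume,
\[D'^n\vol(F)=\int T_n1_F\le D^n\vol(Y_{Cn}).\]
So $D'\le D$, and symmetrically $D\le D'$. Thus $P=T_1/D$ is a Markov operator that preserves volume.

Let $a_r=\exp(rH)$ be the split torus, and let $\fu$ be a longest restricted root space. We normalize so that $\Ad(a_r^{-1})$ acts on $\fu$ by $e^r$. For $r>0$, its other eigenvalues are then at most $e^{r/2}$, and $\|\Ad a_r^{\pm1}\|=e^r$. The subalgebra $\fu$ is abelian. Let $\pr\colon\fg\to\fu$ be the orthogonal projection.

Suppose that $b$ is uniformly distributed in $K$, or has a bounded compactly supported density on $G$. Then
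\begin{equation}\label{eq:remez}
\mathbb P\big(|\pr\Ad(b^{-1})Z|\le\epsilon|Z|\big)\le C\epsilon^c\qquad(Z\in\fg\setminus\{0\},\ \epsilon>0).
\end{equation}
Indeed, the functions $b\mapsto\pr\Ad(b^{-1})Z$ form a finite-dimensional space of real analytic functions. By simplicity of $\fg$ and the Iwasawa decomposition, none with $Z\neq0$ vanishes identically on $K$.

\subsection{Hecke points separate at every scale}
For $x\in Y$, let $\mu_x$ be the probability measure defined by $P^nf(x)=\int f\,d\mu_x$. The measure $dk_n(x,y)=d\mu_x(y)\,dx$ on $Y\times Y$ is invariant under the diagonal action of $G$. For $E\subset G$, put
\[\mu_{x,y}(E)=\sum_{\zeta\in E}\mu_x(\{y\zeta\}),\qquad M_r(x,y)=\mu_{x,y}(B(e^{-r})).\]
Then $\mu_{xg,yg}(E)=\mu_{x,y}(gEg^{-1})$. Unfolding gives
\begin{equation}\label{eq:unfold}
\int_Y\int_{B(\rho)}f(z\zeta)\,d\mu_{x,z}(\zeta)\,dz=m(B(\rho))\int f\,d\mu_x.
\end{equation}

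\begin{lemma}\label{lem:branch}
Let $0<a<b$ with $da<\log D$, and let $C_1>0$. There is an $\eta>0$ such that for all large $n$,
\[k_n\{(x,y):x\in Y_{C_1n},\ M_{bn}(x,y)\geq e^{-\eta n}M_{an}(x,y)\}\le e^{-\eta n}.\]
\end{lemma}

\begin{proof}
Fix $a$ and $C_1$, and call $b$ \emph{bad} if the conclusion fails. This means that along a sequence of $n$, there are sets $\cR\subset Y_{C_1n}\times Y$ with $k_n(\cR)\gtrsim1$ on which $M_{bn}\gtrsim M_{an}$. We first show that if $b$ is bad, then so is $b+(b-a)/10$.

Put $\tau=(b-a)n/5$. Let $\sigma$ be the self-adjoint operator on $L^2(k_n)$ that averages over $Ka_\tau K$, and let $g$ be a product of two independent random elements of $Ka_\tau K$. By Cauchy--Schwarz,
\[\int_\cR\mathbb P(pg\in\cR)\,dk_n(p)=\|\sigma1_\cR\|^2\geq\frac{k_n(\cR)^2}{\vol(Y_{Cn})}\gtrsim1.\]
Since $k_n(\cR)\lesssim1$, we have $\mathbb P(pg\in\cR)\gtrsim1$ for all $p$ in a subset of $\cR$ of measure $\gtrsim1$. Fix such a $p$.

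As $\|\Ad g^{\pm1}\|\le e^{2\tau}$, we have
\[gB(e^{-bn})g^{-1}\subset B(e^{-an}),\qquad B(e^{-bn})\subset gB(e^{-an})g^{-1}.\]
Hence, whenever $pg\in\cR$,
\[\mu_p(gB(e^{-bn})g^{-1})=M_{bn}(pg)\gtrsim M_{an}(pg)\geq M_{bn}(p)\gtrsim M_{an}(p).\]
On the other hand, applying \eqref{eq:remez} twice shows that $|\Ad(g^{-1})Z|\geq e^\tau|Z|$ outside an event of probability $Ce^{-c\tau}$. So a given $\zeta$ with $|\zeta|\geq e^{-bn-\tau/2}$ lies in $gB(e^{-bn})g^{-1}$ with probability at most $Ce^{-c\tau}$. Taking expectations,
\[M_{an}(p)\lesssim M_{bn+\tau/2}(p)+e^{-c\tau}M_{an}(p).\]
Therefore $M_{bn+\tau/2}(p)\gtrsim M_{an}(p)$, as claimed.

So if some $b$ is bad, then there are arbitrarily large bad $b$. For large $b$, Lemma~\ref{lem:sep} shows that $M_{bn}(x,y)=D^{-n}$ whenever $x\in Y_{C_1n}$ and $y$ is in the support of $\mu_x$. Thus $M_{an}\lesssim D^{-n}$ on a set of measure $\gtrsim1$. But \eqref{eq:unfold}, with $\rho=e^{-an}/2$, gives
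\[\mu_x\{y:M_{an}(x,y)\le\epsilon\}\le C\epsilon\,e^{dan}\vol(Y_{Cn})\qquad(x\in Y_{C_1n}).\]
This contradicts $da<\log D$.
\end{proof}

\subsection{Two lemmas on matrix coefficients}
Let $\fu_0\subset\fu$ be a subspace of dimension one or two. Together with its image under the Cartan involution, it generates a subalgebra $\fl$ containing $H$, isomorphic to $\mathfrak{sl}_2(\bR)$ or $\mathfrak{sl}_2(\bC)$. The centralizer $\fc$ of $H$ in $\fl$ acts on $\fu_0\cong\bR$ or $\bC$ by scalar multiplication. The subalgebras $\fl$ of a given dimension are conjugate under $K$, so the constants below do not depend on $\fu_0$. We write $\mathcal U(\cdot)$ for enveloping algebras, and $S_j$ for the $L^2$ Sobolev norm of order $j$ on $Y$.

\begin{lemma}\label{lem:casimir}
There is a $c>0$ such that for every $j$ there is a $j'$ with the following property. If $p\in\mathcal U(\fc)$ has degree at most $j$ and bounded coefficients, then for $v,w\in C_c^\infty(Y)$ and $R\geq0$,
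\[|\langle\pi(a_R)pv,w\rangle|\le C_j\big(\|v\|\,S_2(w)+e^{-cR}S_{j'}(v)S_{j'}(w)\big).\]
\end{lemma}

The point is that the order of the Sobolev norm in the first term does not depend on $j$.

\begin{proof}
Restrict $\pi$ to the subgroup with Lie algebra $\fl$. It splits into a tempered part and a direct integral of complementary series and trivial representations. On the tempered part, matrix coefficients of smooth vectors decay exponentially \cite{CHH}, which gives the second term.

On the other part, the Casimir operators are bounded. The complexification of $\fl$ is a sum of one or two copies of $\mathfrak{sl}_2(\bC)$. Choose standard bases $(E_i,H_i,F_i)$ with $E_i\in\fu_0\otimes\bC$ and with the $H_i$ spanning $\fc\otimes\bC$. The Casimir elements $\Omega_i$ satisfy
\[H_i^2=\Omega_i+2H_i-4E_iF_i.\]
So $p$ is a sum of terms of two kinds. The first kind is a polynomial in the $\Omega_i$ times a product of distinct $H_i$. The $H_i$ commute with $\pi(a_R)$ and can be moved onto $w$, so these terms contribute $O(\|v\|S_2(w))$. The second kind has the form $E_iq$ with $q\in\mathcal U(\fl)$. Since $\pi(a_R)E_i=e^{-R}E_i\pi(a_R)$, these terms contribute $O(e^{-R}S_{j'}(v)S_1(w))$.
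\end{proof}

\begin{lemma}\label{lem:parts}
Fix $U\in\fu$, an integer $k\geq1$, and $f\in C_c^\infty(Y)$. Put $\psi=U^kf$. For $V\in\fu$ with $|V|\geq1$, let $\Psi_V(y)=\psi(y\exp V)\psi(y)$, and let $\fu_0$ be the span of $U$ and $V$. Then
\[\Psi_V=|V|^{-k}\sum_ip_i\Phi_i,\]
where the number of terms is bounded, each $p_i\in\mathcal U(\fc)$ has degree at most $k$ and bounded coefficients, and $S_j(\Phi_i)\le C_j|V|^{2j}$ for all $j\geq0$. The bounds are independent of $V$.
\end{lemma}

\begin{proof}
Given $U_1\in\fu_0$, there is a $W\in\fc$ with $[W,V]=U_1$ and $|W|\le C|U_1|/|V|$. Since $\fu$ is abelian,
\[\pi(\exp V)\,U_1=W\pi(\exp V)-\pi(\exp V)\,W.\]
Apply this to the first factor of $\pi(\exp V)U_1\cdots U_k$, where $U_i\in\fu_0$. In the second term, commute $W$ to the right, using $[W,\fu_0]\subset\fu_0$. Each resulting term has $k-1$ factors from $\fu_0$ next to $\pi(\exp V)$, and has gained a factor $|V|^{-1}$. By induction,
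\[\pi(\exp V)\psi=|V|^{-k}\sum p'_i\,\pi(\exp V)f_i,\]
where the $p_i'$ are as in the statement and the $f_i$ are derivatives of $f$ of bounded order with bounded coefficients. Multiply by $\psi$ and use the Leibniz rule. Each $\Phi_i$ is then the product of $\pi(\exp V)f_i$ with a derivative of $\psi$. The Sobolev bound follows from $\|\Ad\exp V\|\le C|V|^2$.
\end{proof}

\subsection{Decay on derivatives}

\begin{prop}\label{prop:decay}
For every $Z\in\fg$ and $f\in C_c^\infty(Y)$, the norm $\|P^nZf\|_2$ decays exponentially in $n$.
\end{prop}

\begin{proof}
The conjugates of a nonzero $U\in\fu$ span $\fg$, and $P$ commutes with $\pi(G)$. So we may take $Z=U$, with $f$ real. The spectral theorem for $U$ gives
\[\|UP^nf\|\le\|U^kP^nf\|^{1/k}\|f\|^{1-1/k}.\]
It therefore suffices to treat $\psi=U^kf$, where $k=4(2d+5)$. Put
\[r=\frac{n\log D}{2d},\qquad\ell=\epsilon r,\qquad R=r+\ell,\]
where $0<\epsilon\le1/8$ will be chosen in terms of $G$ and $k$. Fix a smooth compactly supported probability density $\beta$ on $G$. Choose $C_1$ so that for all large $n$ and all $b$ in the support of $\beta$, the function $P^n\pi(ba_R)\psi$ is supported in $Y_{C_1n}$.

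\smallskip\noindent\emph{Step 1: pairs of nearby Hecke points.}
Given $x\in Y$, pick $y$ according to $\mu_x$ and pick $\zeta_1$ uniformly in $B(e^{-r})$. Put $z=y\zeta_1^{-1}$. Then pick $\zeta_2$ according to $\mu_{x,z}$ conditioned on $B(e^{-r})$, and put $\zeta=\zeta_1^{-1}\zeta_2$. By \eqref{eq:unfold}, the points $y=z\zeta_1$ and $y\zeta=z\zeta_2$ are independent and identically distributed given $z$. So for any real function $\varphi$,
\[|P^n\varphi(x)|^2\le\mathbb E\big[\,\mathbb E(\varphi(y)\mid z)^2\big]=\mathbb E[\varphi(y\zeta)\varphi(y)].\]
Let $\fm$ be the integral, over $x\in Y_{C_1n}$, of the law of $(y,\zeta)$. Its marginal on $Y$ is bounded by the volume measure and is supported in $Y_{Cn}$. In particular, its total mass is $\lesssim1$. Since $\pi$ is unitary and commutes with $P$,
\begin{equation}\label{eq:vdc}
\|P^n\psi\|^2=\int\|P^n\pi(ba_R)\psi\|^2\beta(b)\,db\le\iint\psi(y\zeta ba_R)\,\psi(yba_R)\,\beta(b)\,db\,d\fm(y,\zeta).
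\end{equation}

We always have $|\zeta|\le2e^{-r}$. Outside an event of probability $O(e^{-\ell/4})$, we have $\zeta_1B(e^{-r-\ell/4})\subset B(e^{-r})$. In that case, the conditional probability that $|\zeta|<e^{-r-\ell/2}$ is at most $M_{r+\ell/2}(x,y)/M_{r+\ell/4}(x,y)$. By Lemma~\ref{lem:branch},
\begin{equation}\label{eq:notclose}
\fm\{|\zeta|<e^{-r-\ell/2}\}\le e^{-cn}\quad\text{for large }n.
\end{equation}

\smallskip\noindent\emph{Step 2: shearing.}
Put $V(\zeta,b)=e^R\pr\Ad(b^{-1})\log\zeta$, so that $|V(\zeta,b)|\le Ce^\ell$. The other components of $\Ad(a_R^{-1}b^{-1})\log\zeta$ have size $O(e^{\ell-R/2})$. Hence $a_R^{-1}b^{-1}\zeta ba_R$ lies within $Ce^{3\ell-R/2}\le Ce^{-\ell}$ of $\exp V(\zeta,b)$. It follows that
\[\psi(y\zeta ba_R)\,\psi(yba_R)=\Psi_V(yba_R)+O(e^{-\ell})\]
for every $V\in\fu$ within $e^{-\ell}$ of $V(\zeta,b)$.

Let $\varrho$ be a fixed smooth probability density on the unit ball of $\fu$, rescaled to the ball of radius $e^{-\ell}$. Let $\chi_V$ be the push-forward of the measure
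\[\varrho(V(\zeta,b)-V)\,\beta(b)\,db\,d\fm(y,\zeta)\]
under the map $(y,\zeta,b)\mapsto yb$. Then \eqref{eq:vdc} becomes
\begin{equation}\label{eq:main}
\|P^n\psi\|^2\le\int_{|V|\le Ce^\ell}\langle\pi(a_R)\Psi_V,\chi_V\rangle\,dV+e^{-\ell+o(n)}.
\end{equation}
The function $b\mapsto\varrho(V(\zeta,b)-V)\beta(b)$ has $C^j$ norm $O(e^{(d+2j)\ell})$. Integrate by parts in $b$, and use the bound on the marginal of $\fm$. We find that $\chi_V$ is a smooth function supported in $Y_{Cn}$, with $C^j$ norm $O(e^{(d+2j)\ell})$. Thus
\[S_j(\chi_V)\lesssim e^{(d+2j)\ell}.\]

\smallskip\noindent\emph{Step 3: cancellation.}
By \eqref{eq:notclose} and \eqref{eq:remez}, the set where $|V(\zeta,b)|\le2e^{\ell/4}$ has exponentially small measure for $\beta(b)\,db\,d\fm$. So the range $|V|\le e^{\ell/4}$ contributes an exponentially small amount to \eqref{eq:main}. In the remaining range, Lemmas~\ref{lem:parts} and~\ref{lem:casimir} give
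\[|\langle\pi(a_R)\Psi_V,\chi_V\rangle|\lesssim e^{-k\ell/4}e^{(d+4)\ell}+e^{-cR}e^{C_k\ell},\]
where $c$ and $C_k$ do not depend on $\epsilon$. The domain of integration has volume $O(e^{d\ell})$. By the choice of $k$, the first term contributes $\lesssim e^{-\ell}$. Choose $\epsilon$ so that $(C_k+d)\epsilon\le c/2$. The second term then contributes $\lesssim e^{-cR/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Let $f\in C_c^\infty(Y)$ be nonnegative and nonzero. The function $Pf-f$ has compact support and integral zero. As $Y$ is connected, it is the divergence of a compactly supported vector field. That is, $Pf-f=\sum Z_if_i$ with $Z_i\in\fg$ and $f_i\in C_c^\infty(Y)$.

By Proposition~\ref{prop:decay}, the sequence $P^nf$ converges exponentially fast in $L^2(Y)$. Since $ZP^nf\to0$ for every $Z\in\fg$, the limit is constant. If $Y$ has infinite volume, then the limit is zero, and $\|P^nf\|_2$ decays exponentially. This is impossible, because
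\[0<\int f=\int P^nf\le\vol(Y_{Cn})^{1/2}\|P^nf\|_2\lesssim\|P^nf\|_2.\qedhere\]
\end{proof}

\section{Discreteness of commensurators}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Under hypothesis (2), Propositions~\ref{prop:subexp} and~\ref{prop:finite} show that $\Gamma$ is a lattice. Its commensurator is dense, so it is arithmetic by Theorem~\ref{thm:margulis}.

Under hypothesis (1), the commensurator is dense, and so it contains a finitely generated dense free subgroup \cite{BrG}. Since $G$ has a compact Cartan subgroup, the elliptic elements of $G$ contain a nonempty open set. Hence the commensurator contains an elliptic element $t$ of infinite order, and (2) holds with $\gamma_0=1$.\qed

\subsection{Applications}
We use the following result of Venkataramana, in the form given in \cite[Section 2]{FMvL}. Let $\mathbf G$ be an absolutely simple adjoint group over a number field $k$. A finitely generated subgroup of $\mathbf G(k)$ that contains an infinite arithmetic subgroup is $S$--arithmetic, where $S$ consists of the archimedean places and the places at which the subgroup is unbounded.

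\begin{proof}[Proof of Corollary~\ref{cor:rankone}]
Part (1) is immediate from Theorem~\ref{thm:main}(1). For part (2), let $\Lambda$ be the lattice, and suppose that $\Comm_G(\Gamma)$ is dense. We verify hypothesis (2) of Theorem~\ref{thm:main}, which contradicts the thinness of $\Gamma$.

Let $\mathbf G$ be the adjoint group over a number field $k$ that defines $\Lambda$. Since $\Gamma$ is Zariski dense, $\Comm_G(\Gamma)\subset\mathbf G(k)$ by a theorem of Borel \cite{Bor}. Let $\Theta<\Comm_G(\Gamma)$ be a finitely generated dense subgroup containing $\Lambda$. It is $S$--arithmetic, and since it is not discrete, $S$ contains a finite place $v$ at which $\mathbf G$ is isotropic.

The closure of $\Gamma$ in $\mathbf G(k_v)$ is an infinite compact $p$--adic Lie group. Its Lie algebra is normalized by $\Lambda$, whose closure is open by strong approximation. So this Lie algebra is a nonzero ideal, and the closure of $\Gamma$ is open. The regular semisimple elements of $\mathbf G(k_v)$ that lie in a $k_v$--isotropic maximal torus form an open set accumulating at the identity. Therefore $\Gamma$ contains an element $\gamma_0$ of infinite order which lies in a maximal $k$--torus $\mathbf T$ that is isotropic over $k_v$.

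By the Dirichlet unit theorem for tori \cite[\S5.4]{PR}, the $S$--integral points of $\mathbf T$ include an element $t$ that generates an unbounded subgroup of $\mathbf T(k_v)$. Passing to a power, we may assume that $t\in\Theta$. As $\gamma_0$ is bounded at $v$, the group $\langle t,\gamma_0\rangle$ is isomorphic to $\bZ^2$. It lies in a Cartan subgroup of $G$, whose split rank is at most one, so it is not discrete.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:LU}]
Call the two generators $a$ and $b$, and let $\Gamma=\Delta_q\cap\SL_2(\bZ)$. This group is discrete and is commensurated by $\Delta_q$. It contains the parabolics $a$ and $b^s$, which have different fixed points. So it is Zariski dense, and $\delta(\Gamma)>1/2$ by Beardon \cite{Bea}.

The elements $ab^{\pm1}$ have traces $2\pm q$, so one of them is elliptic. It has infinite order, because its trace is not an algebraic integer. Theorem~\ref{thm:main}, applied in $\mathrm{PSL}_2(\bR)$, shows that $\Gamma$ has finite index in $\SL_2(\bZ)$.

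The same traces show that $\Delta_q$ is unbounded at every prime dividing $s$. By Venkataramana's result, $\Delta_q$ has finite index in $\SL_2(\bZ[1/s])$. In particular, it contains a copy of a finite index subgroup of the additive group $\bZ[1/s]$. Such a group is abelian and not cyclic, so $\Delta_q$ is not free.
\end{proof}

\end{document}
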